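\documentclass[12pt]{amsart}
\calclayout
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\title[On the onset of the intermediate state]{On the onset of the intermediate state in the 3D Ginzburg--Landau model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q56, 35J50, 35B25, 82D55}
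\keywords{Ginzburg--Landau, type-I superconductors, intermediate state, Meissner solution, isoflux problem}

\begin{document}

\begin{abstract}
A type-I superconductor leaves the Meissner state before the applied field reaches the thermodynamic critical value $H_c$, at a threshold that depends on its shape. We determine this threshold in the three-dimensional Ginzburg--Landau model, for every fixed $\kappa\le 1/\sqrt2$, in the limit of a large sample. It equals $H_c/R$, where $R$ is the value of a flux-versus-length problem. Below it, the global minimizer is unique up to gauge and has neither vortices nor normal regions. Above it, a macroscopic flux enters the sample. For ellipsoids this proves the formula of Peierls and London. For $\kappa>1/\sqrt2$ we find the threshold for macroscopic flux penetration.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem and background}
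A superconductor expels a weak magnetic field. This is the Meissner effect. In a type-I material, such as tin or lead, the normal phase becomes favorable when the field exceeds the thermodynamic critical value $H_c$. A bounded sample, however, distorts the field around it, and flux enters before the applied field reaches $H_c$. The resulting mixture of normal and superconducting regions is called the \emph{intermediate state}. The thermodynamic theory of Peierls \cite{Pei} and London \cite{Lon} predicts that, in an ellipsoid with demagnetizing factor $\mathcal N$, it sets in at the applied field $(1-\mathcal N)H_c$. We refer to \cite{Tin} for the physics.

Our purpose is to derive this prediction from the Ginzburg--Landau model, and to find what replaces it for other shapes. Taking the penetration depth as unit of length, the energy is
$$
GL_L(u,A)=\frac12\int_{\Omega_L}|\nabla_Au|^2+\frac{\kappa^2}2(1-|u|^2)^2+\frac12\int_{\R^3}|\curl A-h\ee|^2 .
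$$
The notation is as follows.
\begin{itemize}
\item The sample is $\Omega_L=L\Omega$, where $\Omega\subset\R^3$ is a fixed smooth domain whose closure is diffeomorphic to a closed ball. A macroscopic sample corresponds to $L\to\infty$.
\item The order parameter is $u\in H^1(\Omega_L,\CC)$. The material is superconducting where $|u|\approx1$ and normal where $|u|\approx0$.
\item The applied field is $h\ee$, with $h\ge0$ and $\ee$ a fixed unit vector.
\item The vector potential is $A\in H^1_\loc(\R^3,\R^3)$, and $\nabla_A=\nabla-iA$. The induced field $B=\curl A$ satisfies $B-h\ee\in L^2(\R^3)$.
\item The material parameter $\kappa>0$ is \emph{fixed}. Type I means $\kappa<1/\sqrt2$, type II means $\kappa>1/\sqrt2$, and $H_c=\kappa/\sqrt2$.
\end{itemize}
The energy is unchanged by the gauge transformations $(u,A)\mapsto(ue^{i\phi},A+\nabla\phi)$. We define the first critical field as the end of the Meissner phase:
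$$
H_{c_1}(L)=\sup\{h_0 \ |\ \text{for all }h\in[0,h_0],\text{ every global minimizer has }|u|\ge\tfrac12\text{ in }\Omega_L\}.
$$

The rigorous theory of the first critical field has been developed in the opposite regime, where $L$ is fixed and $\kappa\to\infty$. The two-dimensional results are collected in \cite{SS}. In three dimensions, after the work of Alama, Bronsard, and Montero \cite{ABM} on the ball, the leading order was found by Baldo, Jerrard, Orlandi, and Soner \cite{BJOS}. Rom\'an \cite{Rom} obtained it with an error $O(\log\log\kappa)$, and Rom\'an, Sandier, and Serfaty \cite{RSS} reduced the error to $O(1)$ under a nondegeneracy condition. Recent work on samples with pinning \cite{Rom26,DRY} also concerns large $\kappa$. Bates and Pan \cite{BP} studied Meissner solutions of large samples in the limiting model $\kappa=\infty$.

For type-I materials, the flux patterns inside the intermediate state have been analyzed in \cite{CKO,COS,CGOS}. These works treat a laterally periodic plate in a perpendicular field, a geometry in which the flux is forced to cross the sample and there is no Meissner phase. At fixed $\kappa$, Dutour \cite{Dut} described the phase diagram for doubly periodic planar configurations. The one-dimensional Meissner profile has been studied, in connection with superheating, by Bolley and Helffer \cite{BH}. To our knowledge, the limit of $H_{c_1}(L)$ at fixed $\kappa$ has not been determined for any bounded three-dimensional body, including the ball.

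\subsection{Main results}
A body that expels the field completely is surrounded by the field $h\nabla\psi(x/L)$, where
\begin{equation}\label{psi}
\Delta\psi=0\ \text{ in }\R^3\setminus\overline\Omega,\qquad \partial_\nu\psi=0\ \text{ on }\partial\Omega,\qquad \psi-\ee\cdot x\to0\ \text{ at infinity}.
\end{equation}
Let $\dist_\Omega(x,y)$ be the infimum of the lengths of curves in $\overline\Omega$ joining $x$ and $y$, and set
\begin{equation}\label{R}
R=\sup_{x\ne y\in\partial\Omega}\frac{\psi(x)-\psi(y)}{\dist_\Omega(x,y)}\in(0,\infty).
\end{equation}
The numerator measures the energy gained by letting a unit of flux cross the sample from $y$ to $x$, and the denominator measures the cost. Thus \eqref{R} is the large-sample counterpart of the problem introduced in \cite{Rom} and called the \emph{isoflux problem} in \cite{RSS}.

Our first result describes the Meissner phase. We write $d(x)=\dist(x,\partial\Omega_L)$.

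\begin{theorem}\label{thm:below}
Let $0<\kappa\le1/\sqrt2$ and $0<h_0<H_c/R$. There exist $L_0,C,\beta>0$ such that, for $L\ge L_0$ and $0\le h\le h_0$, the global minimizer $(u,A)$ of $GL_L$ is unique up to a gauge transformation. It satisfies $|u|\ge\frac45$ in $\Omega_L$, and
\begin{align*}
1-|u|+|B|&\le C\big(e^{-\beta d}+L^{-1/4}\big)&&\text{in }\Omega_L,\\
|B-h\nabla\psi(x/L)|&\le CL^{-1/4}&&\text{in }\R^3\setminus\overline{\Omega_L}.
\end{align*}
\end{theorem}

The second result holds for all $\kappa$. For a set $U$ in the plane or in space, let
$$
F(u,A;U)=\frac12\int_U|\nabla_Au|^2+\frac{\kappa^2}2(1-|u|^2)^2+|\curl A|^2
$$
be the free energy. Let $\mathcal C_n$ be the class of planar configurations $(v,\alpha)\in H^1_\loc$ that equal $(e^{in\theta},n\nabla\theta)$ outside some disc, $\theta$ being the polar angle. The least energy per unit of flux is
$$
H_*=\inf_{n\ge1}\ \inf_{(v,\alpha)\in\mathcal C_n}\frac{F(v,\alpha;\R^2)}{2\pi n}.
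$$
One has $H_*=H_c$ for $\kappa\le1/\sqrt2$ (Lemma \ref{lem:planar}). For type-II materials, the term $n=1$ is Abrikosov's expression for the bulk lower critical field \cite{Abr}.

\begin{theorem}\label{thm:macro}
Fix $\kappa>0$ and $h\ge0$, and let $(u_L,A_L)$ be global minimizers of $GL_L$.
\begin{enumerate}
\item If $h<H_*/R$, then $F(u_L,A_L;\Omega_L)=o(L^3)$ as $L\to\infty$.
\item If $h>H_*/R$, there exist $c,C>0$ such that, for all large $L$,
$$
\int_{\Omega_L}|\curl A_L|\ge cL^3\qquad\text{and}\qquad \inf_{\Omega_L}|u_L|\le \frac CL .
$$
\end{enumerate}
\end{theorem}

Together, the two theorems locate the onset of the intermediate state.

\begin{theorem}\label{thm:Hc1}
For every $0<\kappa\le1/\sqrt2$,
$$
\lim_{L\to\infty}H_{c_1}(L)=\frac{H_c}{R}.
$$
\end{theorem}

In Proposition \ref{prop:examples} we show that $R=1/(1-\mathcal N)$ for an ellipsoid in a field parallel to one of its axes, which gives the formula of Peierls and London. That formula is usually explained by saying that flux enters when the field at the surface reaches $H_c$. For other shapes this rule can overestimate $H_{c_1}$ by an arbitrarily large factor. The discrepancy is familiar to physicists as the geometrical barrier \cite{Zel}.

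For $\kappa>1/\sqrt2$ our conclusion is weaker than for type I. Theorem \ref{thm:macro} identifies the threshold for macroscopic flux penetration, but it does not exclude a vanishing density of vortices below it.

\smallskip
The method comes from \cite{Rom}. There the energy is split around a well-chosen approximation of the Meissner solution, so that the applied field acts only through the pairing of the vorticity with a single vector field. That pairing is then compared with the free energy. We keep this scheme, but at fixed $\kappa$ both of its ingredients have to change.

First, the Meissner solution has a nonlinear boundary layer in which $|u|$ is not close to $1$. We build this layer and its first correction into the approximation, and we divide by its modulus as in \cite{LM}. Second, vortices no longer carry a logarithmically large energy. We add a gradient to the vector field so as to make its supremum norm almost minimal, which is the problem dual to \eqref{R}. We then estimate the vorticity pointwise, in the manner of Bogomol'nyi \cite{Bog}. Pointwise estimates of this kind were used after an energy splitting in \cite{AJR,CR}. In the boundary layer the pointwise estimate leaves a term without a sign. The main new point is a one-dimensional inequality, Lemma \ref{lem:hardy}, which controls this term for all $\kappa\le1/\sqrt2$ and all surface fields up to $H_c$.

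\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects notation and preliminary facts. Section \ref{sec:layer} treats the boundary layer. In Section \ref{sec:below} we split the energy, construct the approximation of the Meissner solution, and prove Theorem \ref{thm:below}. In Section \ref{sec:Hc1} we prove Theorems \ref{thm:macro} and \ref{thm:Hc1} and examine $R$ in two special cases.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We set
$$
m=\sqrt2\,\kappa,\qquad V(s)=\frac{m^2}8(1-s^2)^2,
$$
so that $H_c=m/2$. We write $\nu$ for the outer normal, $X_T$ for the tangential part of a vector $X$, and $\Omega_L^c=\R^3\setminus\overline{\Omega_L}$. Constants may depend on $\Omega,\ee,\kappa$ and on a bound for $h$, but never on $L\ge1$.

Let $(w,A)\in H^2\times H^1$ on a smooth bounded domain. The current $j=j(w,A)=\operatorname{Im}(\overline w\,\nabla_Aw)$ belongs to $H^1$. Put $\omega=|w|$ and $Y=j/\omega$, with $Y=0$ where $w=0$. Writing $w$ in polar form where it does not vanish, we find that almost everywhere
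\begin{equation}\label{vort}
\begin{gathered}
|\nabla_Aw|^2=|\nabla\omega|^2+|Y|^2,\\
\mu(w,A):=\curl j+\curl A=2\nabla\omega\times Y+(1-\omega^2)\curl A .
\end{gathered}
\end{equation}
The field $\mu$ is the vorticity.

Competitors will be specified as follows. Suppose that $u,A_0\in H^1(\Omega_L)$, and that $B\in h\ee+L^2(\R^3)$ is divergence-free in $\R^3$ and equals $\curl A_0$ in $\Omega_L$. Then $B=\curl A$ for some $A\in H^1_\loc(\R^3)$. Since $\Omega_L$ is simply connected, $A=A_0+\nabla\phi$ in $\Omega_L$ with $\phi\in H^2(\Omega_L)$. Hence $(ue^{i\phi},A)$ is admissible, and its energy can be computed from $(u,A_0,B)$.

\subsection{Minimizers}
Global minimizers exist by the direct method; see \cite[Section 2]{Rom}. They satisfy $|u|\le1$ and
\begin{equation}\label{GL}
\left\{\begin{array}{rcll}
-(\nabla_A)^2u&=&\kappa^2u(1-|u|^2)&\text{in }\Omega_L,\\
\nabla_Au\cdot\nu&=&0&\text{on }\partial\Omega_L,\\
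\curl B&=&j(u,A)\mathbf 1_{\Omega_L}&\text{in }\R^3 .
\end{array}\right.
\end{equation}

\begin{lemma}\label{lem:reg}
In a gauge with $\diver A=0$, a global minimizer has $u\in W^{2,6}(\Omega_L)$ and $A\in W^{2,6}_\loc(\R^3)$. If $\|B\|_{L^2}\le M$ on every ball of radius $4$, then
$$
\|\nabla|u|\|_{L^\infty(\Omega_L)}+\|B\|_{C^{0,1/2}(\R^3)}\le C(M).
$$
\end{lemma}
\begin{proof}
On a ball of radius $4$, choose a gauge with $\diver A=0$ and $\|A\|_{H^1}\le CM$. All the following bounds hold on smaller concentric balls, uniformly in $L\ge1$. Testing the first equation with $\zeta^2u$, where $\zeta$ is a cut-off function, bounds $\nabla_Au$ in $L^2$. Since $-\Delta A=j\mathbf 1_{\Omega_L}$, the potential $A$ is bounded in $H^2\subset L^\infty\cap W^{1,6}$. We have
$$
\Delta u=2iA\cdot\nabla u+|A|^2u-\kappa^2u(1-|u|^2),\qquad \partial_\nu u=i(A\cdot\nu)u .
$$
Estimates for the Neumann problem bound $u$ in $H^2$, and then in $W^{2,6}$. So $\nabla u$ and $j$ are bounded, and $A$ is bounded in $W^{2,6}\subset C^{1,1/2}$. The same argument gives the qualitative statement.
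\end{proof}

\subsection{Extensions of the exterior potential}
The function $\psi$ is smooth up to $\partial\Omega$. It is not constant there, by unique continuation, so $0<R<\infty$. Letting $y\to x$ in \eqref{R} gives
\begin{equation}\label{surface}
|\nabla\psi|\le R\quad\text{on }\partial\Omega .
\end{equation}
Let $\pi$ be the nearest-point projection onto $\partial\Omega$.

\begin{lemma}\label{lem:ext}
There is a Lipschitz function $\psi_1$ on $\overline\Omega$ with $\psi_1=\psi$ on $\partial\Omega$ and $|\nabla\psi_1|\le R$. For every $R'>R$ there is a Lipschitz function $\psi_2$ on $\overline\Omega$ with $\psi_2=\psi\circ\pi$ near $\partial\Omega$ and $|\nabla\psi_2|\le R'$.
\end{lemma}
\begin{proof}
Take $\psi_1(x)=\min_{y\in\partial\Omega}(\psi(y)+R\dist_\Omega(x,y))$. Let $t=\dist(x,\partial\Omega)$. Near $\partial\Omega$ we have $|\psi_1-\psi\circ\pi|\le Rt$ and, by \eqref{surface}, $|\nabla(\psi\circ\pi)|\le R(1+Ct)$. For small $\delta$, let $\zeta(t)=\min\{1,\delta(\log(\delta/t))_+\}$. This function equals $1$ near $0$, vanishes for $t\ge\delta$, and satisfies $|t\zeta'|\le\delta$. Then $\psi_2=\zeta\,\psi\circ\pi+(1-\zeta)\psi_1$ has $|\nabla\psi_2|\le R(1+C\delta)$.
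\end{proof}

\subsection{The planar problem}
Smooth configurations are dense in $\mathcal C_n$, and $\int\curl\alpha=2\pi n$ on $\mathcal C_n$. We denote by $D_r$ the disc of radius $r$.

\begin{lemma}\label{lem:planar}
We have $\frac12\min\{1,m\}\le H_*\le\frac m2$. Moreover, for $\ve\in(0,1)$, $r>0$, and $(v,\alpha)\in H^1(D_r)$ with $|v|\le1$,
\begin{equation}\label{disc}
H_*\Big|\int_{D_r}\curl\alpha\Big|\le(1+\ve)F(v,\alpha;D_r)+C_\ve(1+r).
\end{equation}
\end{lemma}
\begin{proof}
For smooth $(v,\alpha)\in\mathcal C_n$, the planar version of \eqref{vort} gives Bogomol'nyi's bound
$$
\min\{1,m\}\,|\mu|\le|\nabla_\alpha v|^2+|\curl\alpha|^2+\frac{m^2}4(1-|v|^2)^2 .
$$
Since $\int\mu=2\pi n$, the lower bound on $H_*$ follows. For the upper bound, let $r^2=4n/m$, take $\alpha$ rotationally symmetric with $\curl\alpha=\frac m2\mathbf 1_{D_r}$, and take $v=\min\{1,(|z|-r)_+\}e^{in\theta}$. The energy is $\pi mn+O(\sqrt n)$, and we let $n\to\infty$.

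To prove \eqref{disc}, choose an integer $n$ with $|\int_{D_r}\curl\alpha-2\pi n|\le\pi$. The case $n=0$ is trivial, and by conjugation we may assume $n\ge1$. Extend $\curl\alpha$ by a constant in $D_{r+1}\setminus D_r$ and by zero beyond, so that the total flux is $2\pi n$. The constant is at most $1$ in absolute value. The extended field has a potential $\tilde\alpha\in H^1_\loc$ equal to $n\nabla\theta$ outside $D_{r+2}$, and $\tilde\alpha=\alpha+\nabla\phi$ in $D_r$. Define
$$
\tilde v=\begin{cases}\min\{1,r-|z|\}\,ve^{i\phi}&\text{in }D_r,\\ \min\{1,(|z|-r-2)_+\}\,e^{in\theta}&\text{outside }D_r.\end{cases}
$$
Then $(\tilde v,\tilde\alpha)\in\mathcal C_n$, so $2\pi nH_*\le F(\tilde v,\tilde\alpha;\R^2)\le(1+\ve)F(v,\alpha;D_r)+C_\ve(1+r)$.
\end{proof}

\section{The boundary layer}\label{sec:layer}
In this section and the next, $0<m\le1$. We define
\begin{gather*}
k=1+\frac m3,\qquad c_m=\frac{3m\sqrt k}{4(3-2m)},\\
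\Lambda(t)=\max\{k^{-1},\,1-c_me^{-mt}\},\qquad W(t)=m(1-e^{-t}).
\end{gather*}
Note that $\Lambda\ge\frac34$ and $c_m\le\frac{\sqrt3}2$. At depth $t$, the function $\Lambda$ will bound the superconducting density from below, and $W/2$ will bound from above the amount of field that has been screened.

\subsection{A weighted inequality}
\begin{lemma}\label{lem:hardy}
We have $\Lambda\ge W$. For every $D\ge t_1:=\log(1+3/m)$ and every $\sigma\in H^1(0,D)$,
\begin{equation}\label{hardy}
\int_0^D(\Lambda^2-W^2)\,\sigma'^2+(m^2\Lambda^2-W^2)\,\sigma^2\ \ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Theta=\Lambda^2-(1-e^{-t})^2$. The two coefficients in \eqref{hardy} are
$$
\Pi:=\Lambda^2-W^2=(1-m^2)\Lambda^2+m^2\Theta\qquad\text{and}\qquad m^2\Theta .
$$
If $m=1$, then $\Theta\ge0$ because $c_1<1$, and there is nothing to prove. Assume $m<1$.

\step{Step 1. The negative part of $\Theta$.}
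The function $me^{3(1-m)}/(3-2m)$ has logarithmic derivative $3/(m(3-2m))-3$, so its maximum on $(0,1]$ is attained at $m=\frac12$. Therefore
$$
c_me^{3(1-m)}\le\frac{\sqrt3}2\cdot\frac{e^{3/2}}4<1 .
$$
We may thus write $c_m=e^{-(1-m)T}$ with $T\ge3$. For $t\le T$ we have $c_me^{-mt}\le e^{-t}$, hence $\Theta\ge0$. For $t=T+s$ with $s\ge0$, we have $c_me^{-mt}=e^{-T}e^{-ms}$, hence
\begin{equation}\label{neg}
\Theta_-(T+s)\le2e^{-T}(e^{-ms}-e^{-s})\le2e^{-T}(1-m).
\end{equation}
Here we used $y^m-y\le1-m$ for $y\in[0,1]$.

We claim that
\begin{equation}\label{Pi}
\Pi\ge\tfrac9{16}(1-m^2).
\end{equation}
For $t\le T$ this follows from $\Lambda\ge\frac34$. For $t\ge T$ we use $\Lambda\ge1-e^{-3}$, \eqref{neg}, and $2m^2\le1+m$, which give $\Pi\ge(1-m^2)\big((1-e^{-3})^2-e^{-3}\big)$. This proves \eqref{Pi}, and in particular $\Lambda\ge W$.

\step{Step 2. Three integrals.}
By \eqref{neg} and $e^{-T}=c_me^{-mT}$,
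\begin{equation}\label{N0}
2\int_0^\infty\Theta_-\le4e^{-T}\frac{1-m}m=\frac{3(1-m)}{3-2m}\sqrt k\,e^{-mT}\le\sqrt k\,e^{-3m}\le k^{-5}.
\end{equation}
The last step uses $e^{m/3}\ge k$. Similarly, since $e^{-T}(1+T/2)$ decreases in $T$,
\begin{equation}\label{N1}
2m^2\int_0^\infty t\,\Theta_-\le4(1-m^2)e^{-T}\Big(1+\frac{mT}{1+m}\Big)\le10e^{-3}(1-m^2)\le\frac9{16}(1-m^2).
\end{equation}
On $[0,t_1]$ we have $\Theta\ge k^{-2}-(1-e^{-t})^2\ge0$. The substitution $y=1-e^{-t}$ gives
\begin{equation}\label{P}
\int_0^{t_1}\Theta\ge\int_0^{1/k}(k^{-2}-y^2)(1+y+y^2)\,dy=\frac2{3k^3}+\frac1{4k^4}+\frac2{15k^5}\ge k^{-5}.
\end{equation}

\step{Step 3. Conclusion.}
For $s\le t_1\le t\le D$ we have $\sigma(t)^2\le2\sigma(s)^2+2t\int_0^D\sigma'^2$. Average this in $s\in[0,t_1]$ with the weight $\Theta(s)$, and integrate in $t$ against $m^2\Theta_-(t)$, which vanishes on $[0,t_1]$. By \eqref{Pi}--\eqref{P},
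$$
m^2\int_0^D\Theta_-\sigma^2\le m^2\int_0^{t_1}\Theta\sigma^2+\int_0^D\Pi\,\sigma'^2 .
$$
This implies \eqref{hardy}.
\end{proof}

\subsection{The one-dimensional profile}
For $p\in\R^3$ we consider, on $(0,\infty)$, the problem
\begin{equation}\label{profile}
f''=f|a|^2+V'(f),\qquad a''=f^2a,\qquad f'(0)=0,\quad a'(0)=-p,
\end{equation}
with $f-1\in H^2((0,\infty),\R)$ and $a\in H^2((0,\infty),\R^3)$. Its linearization is
$$
\mathcal L(\phi,\alpha)=\big(-\phi''+(|a|^2+V''(f))\phi+2f\,a\cdot\alpha,\ -\alpha''+f^2\alpha+2f\phi\,a\big).
$$

\begin{lemma}\label{lem:apriori}
Let $|p|\le\vt m/2$ with $\vt<1$, and let $(f,a)$ solve \eqref{profile} with $f\ge\gamma:=k^{-1/2}$. Then $a=qp$ for a scalar function $q$, and, with $b=-q'$,
$$
0<q\le\gamma^{-1}e^{-\gamma t},\qquad e^{-t}\le b\le1,\qquad \Lambda\le f^2\le1,\qquad f^{-2}\le1+\vt^2\frac m3 .
$$
Moreover, the quadratic form of $\mathcal L$ is coercive on $H^1(0,\infty)$, with a constant that depends only on $m$ and $\vt$.
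\end{lemma}
\begin{proof}
{\bf Step 1. Bounds on $q$ and $b$.}
Let $q$ be the $H^2$ solution of $q''=f^2q$ with $q'(0)=-1$. Then $a=qp$ by uniqueness. Since $qq'$ increases strictly to $0$, we have $q>0$ and $b>0$. The maximum principle gives $f\le1$. The function $g=f'$ vanishes at $0$ and at infinity, and
$$
-g''+(|a|^2+V''(f))g=2f|p|^2qb\ge0 .
$$
As $f^2\ge\frac34$, we have $V''(f)>0$, and so $f'\ge0$. It follows that $(b^2-f^2q^2)'=-2ff'q^2\le0$, whence $b\ge fq$. Consequently $0\le-b'=f^2q\le b$ and $-q'\ge\gamma q$. Since $b(0)=1$ and $q(0)\le\gamma^{-1}$, the bounds on $b$ and $q$ follow.

\step{Step 2. Bounds on $f$.}
The function $\tau=f^{-2}-1$ is nonincreasing, $\tau'(0)=0$, and
$$
-\tau''+m^2\tau=\frac{2|a|^2}{f^2}-\frac{6f'^2}{f^4}\le Se^{-2\gamma t},\qquad S=\frac{\vt^2m^2k^2}2 .
$$
By comparison,
$$
\tau(t)\le\frac S{4\gamma^2-m^2}\Big(\frac{2\gamma}me^{-mt}-e^{-2\gamma t}\Big).
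$$
From $\gamma\ge1-m/6$ we get $2\gamma+m\ge2k$ and $2\gamma-m\ge\frac23(3-2m)$. Hence
$$
\tau\le\tau(0)\le\frac S{m(2\gamma+m)}\le\frac{\vt^2mk}4\le\vt^2\frac m3,
\qquad 1-f^2\le\tau\le c_me^{-mt}.
$$

\step{Step 3. Coercivity.}
Write $\phi=f\omega$ and $\xi=(1-b)p$. Then $\xi(0)=0$, $\xi'=f^2a$, and $2|\xi|\le\vt W$. Using the equation for $f$ and integrating by parts, we find that the quadratic form equals
$$
Q_0-4\int\xi\cdot(\omega'\alpha+\omega\alpha'),\qquad
Q_0=\int f^2\omega'^2+m^2f^4\omega^2+f^2|\alpha|^2+|\alpha'|^2 .
$$
The second term is bounded in absolute value by
$$
\vt\int f^2|\alpha|^2+|\alpha'|^2+W^2(f^{-2}\omega'^2+\omega^2).
$$
Since $f^2-W^2f^{-2}\ge\Lambda^2-W^2$ and $f^4\ge\Lambda^2$, Lemma \ref{lem:hardy} shows that this is at most $\vt Q_0$.
\end{proof}

\begin{proposition}\label{prop:family}
There is a family of solutions $(f,a)$ of \eqref{profile}, smooth in $p$ for $|p|<m/2$, with $\inf f>\gamma$. For each $\vt<1$ there is $\beta\in(0,1)$ such that the following hold uniformly for $|p|\le\vt m/2$.
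\begin{enumerate}
\item The pair $(f-1,a)$ and each of its derivatives in $(t,p)$ are $O(e^{-\beta t})$.
\item The operator $\mathcal L$, together with the Neumann data at $0$, is an isomorphism from $e^{-\beta t}H^2$ onto $e^{-\beta t}L^2\times\R^4$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal M$ be the set of solutions $(p,f,a)$ with $|p|<m/2$ and $\inf f>\gamma$. It contains $(0,1,0)$. By Lemma \ref{lem:apriori} and the implicit function theorem, the projection from $\mathcal M$ to the ball $\{|p|<m/2\}$ is a local diffeomorphism. It is also proper. Indeed, for $|p|\le\vt m/2$ the lemma and the equations give uniform exponential decay, hence compactness in $H^2$, and the bound $f^{-2}\le1+\vt^2m/3<k$ passes to the limit. So the projection is a covering of a ball, and any sheet is the required family.

Conjugation by $e^{\beta t}$ changes the quadratic form of $\mathcal L$ by $O(\beta)$. This gives (2) for small $\beta$. Differentiating \eqref{profile} in $p$ and $t$, we obtain (1) by induction.
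\end{proof}

\section{Global minimizers below \texorpdfstring{$H_c/R$}{Hc/R}}\label{sec:below}
\subsection{Energy-splitting}
We need the splitting twice, first around an approximate solution and then around an exact one. We therefore state it for a general reference state.

\begin{definition}
A \emph{reference state} is a quadruple $(\rho,A_*,K,\chi)$ with the following properties.
\begin{itemize}
\item The function $\rho\in H^2(\Omega_L)$ is positive on $\overline{\Omega_L}$, with $\partial_\nu\rho=0$ on $\partial\Omega_L$, and $A_*,K\in H^1(\Omega_L,\R^3)$.
\item The function $\chi$ is Lipschitz in $\R^3$ and $C^1$ in $\overline{\Omega_L^c}$. It satisfies $\nabla\chi-h\ee\in L^2(\R^3)$, and $\nabla_T\chi=K_T$ on $\partial\Omega_L$.
\item The field $B_*$, equal to $\curl A_*$ in $\Omega_L$ and to $\nabla\chi$ in $\Omega_L^c$, is divergence-free in $\R^3$.
\end{itemize}
Its \emph{residuals} are
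$$
r_1=\Delta\rho-\rho|A_*|^2-V'(\rho),\qquad r_2=\curl K+\rho^2A_*,\qquad r_3=\curl A_*-K .
$$
We set $\Xi=\nabla\chi-K$ in $\Omega_L$, and denote by $G_*$ the energy of the competitor $(\rho,A_*,B_*)$.
\end{definition}

The field $\Xi$ plays the role of the field $B_0$ of \cite{Rom}. The values of $\chi$ inside $\Omega_L$ are free, and we shall use this freedom to make $\Xi$ small.

\begin{proposition}\label{prop:split}
Let $(u,A)$ be admissible with $u\in H^2(\Omega_L)$. Put $w=u/\rho$, $\sigma=1-|w|^2$, $A'=A-A_*$ in $\Omega_L$, and $B'=\curl A-B_*$ in $\R^3$. Then, with $j'=j(w,A')$,
\begin{equation}\label{split}
GL_L(u,A)=G_*+F_\rho-\int_{\Omega_L}\Xi\cdot\mu(w,A')+\int_{\Omega_L}\Big(\frac12\rho\sigma r_1-r_2\cdot j'+r_3\cdot B'\Big),
\end{equation}
where
$$
F_\rho=\frac12\int_{\Omega_L}\rho^2|\nabla_{A'}w|^2+\frac{m^2}4\rho^4\sigma^2+\frac12\int_{\R^3}|B'|^2 .
$$
\end{proposition}
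\begin{proof}
We have $1-|u|^2=1-\rho^2+\rho^2\sigma$ and
$$
|\nabla_Au|^2=\nabla\rho\cdot\nabla(\rho|w|^2)+\rho^2|\nabla_{A'}w|^2+\rho^2|A_*|^2|w|^2-2\rho^2A_*\cdot j' .
$$
Expanding the squares and using $\partial_\nu\rho=0$, we obtain
$$
GL_L(u,A)=G_*+F_\rho+\int_{\Omega_L}\Big(\frac12\rho\sigma r_1-\rho^2A_*\cdot j'\Big)+\int_{\R^3}(B_*-h\ee)\cdot B' .
$$
The field $B'$ is divergence-free, so it is orthogonal in $L^2(\R^3)$ to the gradient $\nabla\chi-h\ee$. The last integral therefore equals
$$
\int_{\R^3}(B_*-\nabla\chi)\cdot B'=\int_{\Omega_L}(r_3-\Xi)\cdot B' .
$$
Since $\nabla_T\chi=K_T$ on the boundary, integration by parts gives $\int_{\Omega_L}\Xi\cdot\curl j'=-\int_{\Omega_L}j'\cdot\curl K$. Hence
$$
-\int_{\Omega_L}\rho^2A_*\cdot j'=-\int_{\Omega_L}\Xi\cdot\curl j'-\int_{\Omega_L}r_2\cdot j' ,
$$
and \eqref{split} follows.
\end{proof}

The next estimate takes the place of the vortex lower bounds used for large $\kappa$.

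\begin{proposition}\label{prop:coercive}
For every $\vt\in(0,1)$ there exist $\ve_0,L_0>0$ with the following property. Suppose that $L\ge L_0$ and that, in $\Omega_L$,
\begin{equation}\label{hyp}
\Lambda(d)-\ve_0\le\rho^2\le2,\qquad 2|\Xi|\le\vt W(d)+\ve_0 .
\end{equation}
Then every $(u,A)$ as in Proposition \ref{prop:split} with $|u|\le1$ satisfies
$$
\int_{\Omega_L}\Xi\cdot\mu(w,A')\le\frac{1+\vt}2F_\rho .
$$
\end{proposition}
\begin{proof}
Take $\ve_0\le\frac14$, and let $\omega=|w|$ and $Y=j'/\omega$. By \eqref{vort},
$$
2\,\Xi\cdot\mu\le(\vt W+\ve_0)\big(2|\nabla\omega||Y|+|\sigma||B'|\big).
$$
Moreover,
$$
W\big(2|\nabla\omega||Y|+|\sigma||B'|\big)\le\rho^2|Y|^2+|B'|^2+W^2\rho^{-2}|\nabla\omega|^2+\tfrac14W^2\sigma^2 .
$$
Integrating, and using $\rho^4\ge\Lambda^2-2\ve_0$, we get $2\int\Xi\cdot\mu\le(2\vt+C\ve_0)F_\rho-\vt I$, where
$$
I=\int_{\Omega_L}(\Lambda^2-W^2)\rho^{-2}|\nabla\omega|^2+\frac14(m^2\Lambda^2-W^2)\sigma^2 .
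$$
Since $\rho\omega=|u|\le1$, we have $|\nabla\sigma|\le2\rho^{-1}|\nabla\omega|$. As $\Lambda\ge W$,
$$
4I\ge\int_{\Omega_L}(\Lambda^2-W^2)|\nabla\sigma|^2+(m^2\Lambda^2-W^2)\sigma^2 .
$$
Note also that $\int_{\Omega_L}|\nabla\sigma|^2+\sigma^2\le CF_\rho$.

In $\{d<\sqrt L\}$ we use normal coordinates, whose Jacobian is $1+O(L^{-1/2})$, and apply Lemma \ref{lem:hardy} on almost every normal segment. This region contributes at least $-CL^{-1/2}F_\rho$. In $\{d\ge\sqrt L\}$ we have $m^2\Lambda^2-W^2\ge-2e^{-m\sqrt L}$. Altogether,
$$
\int_{\Omega_L}\Xi\cdot\mu\le(\vt+C\ve_0+CL^{-1/2})F_\rho ,
$$
and it remains to choose $\ve_0$ small and $L_0$ large.
\end{proof}

\subsection{An approximation of the Meissner solution}
Fix $h_0<H_c/R$, and then $R'>R$ and $\vt<1$ with $h_0R'=\vt m/2$.

\begin{proposition}\label{prop:approx}
For $L$ large and $0\le h\le h_0$, there is a reference state such that
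\begin{enumerate}
\item $\|r_1\|_{L^2}+\|r_2\|_{L^2}+\|r_3\|_{L^2}\le C/L$ and $\|r_3\|_{L^\infty}\le C/L^2$;
\item $\Lambda(d)-C/L\le\rho^2\le1+C/L$ and $2|\Xi|\le\vt W(d)+CL^{-1/2}$;
\item $|1-\rho|+|B_*|\le Ce^{-\beta d}$ in $\Omega_L$, and $|B_*-h\nabla\psi(x/L)|\le C/L$ in $\Omega_L^c$;
\item $|\nabla\rho|\le C$, and $|\nabla B_*|\le C$ in $\Omega_L$ and in $\Omega_L^c$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1. Boundary-layer calculus.}
Take $\beta$ from Proposition \ref{prop:family}. Let $\mathcal S$ be the class of smooth scalar or vector functions $\Phi(t,y,h)$ on $[0,\infty)\times\partial\Omega\times[0,h_0]$ that are $O(e^{-\beta t})$ together with each of their derivatives. A prime denotes $\partial_t$. Let $\zeta$ be a fixed smooth cut-off function, equal to $1$ near $0$, with small support. For $\Phi\in\mathcal S$ and $x\in\Omega_L$, put
$$
[\Phi](x)=\zeta(d/L)\,\Phi(d,y,h),\qquad y=\pi(x/L).
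$$
We have $\nabla d=\nn:=-\nu(y)$, and each derivative of $y$ or $\nn$ produces a factor $1/L$. Expanding the coefficients of the normal coordinates in $d/L$, we obtain
\begin{equation}\label{calculus}
\curl[\Phi]=[\nn\times\Phi']+L^{-1}[\mathcal D_1\Phi]+O_2,\qquad
\Delta[\Phi]=[\Phi'']+L^{-1}[\mathcal D_2\Phi]+O_2 .
\end{equation}
Here $\mathcal D_1,\mathcal D_2$ are differential operators that preserve $\mathcal S$ and do not depend on $L$, and $O_2$ stands for a term bounded by $CL^{-2}e^{-\beta d/2}$. All errors caused by $\zeta$ are of this type. An $O_2$ term has norm at most $C/L$ in $L^2(\Omega_L)$.

\step{Step 2. The leading order.}
Let $\mathbf H=h\nabla\psi(y)$. This vector is tangent to $\partial\Omega$, and $|\mathbf H|\le\vt m/2$ by \eqref{surface}. Let $(f_0,a_0)$ be the profile of Proposition \ref{prop:family} with $p=\nn\times\mathbf H$, and put $K_0=\nn\times a_0'$. Then $f_0-1,a_0,K_0\in\mathcal S$, the field $a_0$ is tangential, and
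\begin{equation}\label{order0}
K_0=b\,\mathbf H,\qquad \nn\times K_0'+f_0^2a_0=0 .
\end{equation}
With $f_1,a_1,K_1,K_2\in\mathcal S$ still to be chosen, we set
\begin{gather*}
\rho=1+[f_0-1]+L^{-1}[f_1],\qquad A_*=[a_0]+L^{-1}[a_1],\\
K=[K_0]+L^{-1}[K_1]+L^{-2}[K_2].
\end{gather*}
For $i=0,1$, let $\phi_i$ be the harmonic function outside $\Omega$ that decays at infinity and whose normal derivative on $\partial\Omega$ is the surface curl of $a_i(0,\cdot)_T$. Define
$$
\chi(x)=Lh\,\psi(x/L)+\phi_0(x/L)+L^{-1}\phi_1(x/L)\qquad\text{in }\Omega_L^c .
$$
Then $\partial_\nu\chi=\nu\cdot\curl A_*$ on $\partial\Omega_L$, so $B_*$ is divergence-free. Inside $\Omega_L$ we define $\chi$ by the same formula, with $\psi$ replaced by the function $\psi_2$ of Lemma \ref{lem:ext} and with smooth extensions of $\phi_0,\phi_1$.

\step{Step 3. The correction.}
By \eqref{profile}, \eqref{calculus}, and \eqref{order0}, the residuals vanish at order $1$. They vanish at order $1/L$ provided that
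\begin{align*}
-f_1''+(|a_0|^2+V''(f_0))f_1+2f_0\,a_0\cdot a_1&=\mathcal D_2(f_0-1),\\
\nn\times K_1'+f_0^2a_1+2f_0f_1a_0&=-\mathcal D_1K_0,\\
K_1&=\nn\times a_1'+\mathcal D_1a_0 .
\end{align*}
We use the third equation to define $K_1$. The second then becomes
$$
-(a_1)_T''+f_0^2a_1+2f_0f_1a_0=g,\qquad g:=-\mathcal D_1K_0-\nn\times(\mathcal D_1a_0)'\in\mathcal S .
$$
Its normal component is solved by $a_1\cdot\nn=f_0^{-2}g\cdot\nn$. What remains is the system
$$
\mathcal L\big(f_1,(a_1)_T\big)=\big(\mathcal D_2(f_0-1),\,g_T\big).
$$
We supplement it with the boundary conditions $f_1'(0)=0$ and $K_1(0)_T=\nabla_T\phi_0$. The latter prescribes $(a_1)_T'(0)$, and its data are known because $\phi_0$ depends only on $a_0$.

By Proposition \ref{prop:family}, this problem has a unique solution, which belongs to $\mathcal S$, as one sees by differentiating in $(y,h)$. The vector part of the solution is indeed tangential, because its normal component solves $-\alpha''+f_0^2\alpha=0$ with $\alpha'(0)=0$. Finally, we take $K_2=e^{-t}\nabla_T\phi_1$. Then $\partial_\nu\rho=0$ and $K_T=\nabla_T\chi$ hold exactly on $\partial\Omega_L$, and the three residuals are $O_2$. This proves (1).

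\step{Step 4. Pointwise bounds.}
Properties (3) and (4) follow from the construction, and the bounds on $\rho$ in (2) follow from Lemma \ref{lem:apriori}. For $d\le\sqrt L$ we have $\psi_2=\psi\circ\pi$ near $x/L$, so that
$$
\Xi=(1-b)\mathbf H+O(L^{-1/2}).
$$
Here $2(1-b)|\mathbf H|\le\vt W(d)$ by Lemma \ref{lem:apriori}. For $d\ge\sqrt L$, both $K$ and $m-W(d)$ are $O(1/L)$, and $2|\nabla\chi|\le2h_0R'+C/L=\vt m+C/L$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:below}}
\begin{proof}
Let $(u,A)$ be a global minimizer, in the gauge of Lemma \ref{lem:reg}.

\step{Step 1. The excess energy is small.}
We split the energy around the reference state of Proposition \ref{prop:approx}, which satisfies \eqref{hyp} for large $L$. We have $GL_L(u,A)\le G_*$ and $|j'|\le C|\nabla_{A'}w|$. Propositions \ref{prop:split} and \ref{prop:coercive} give
$$
0\ge\frac{1-\vt}2F_\rho-\frac CL\,F_\rho^{1/2},\qquad\text{that is,}\qquad F_\rho\le CL^{-2}.
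$$

\step{Step 2. Uniform estimates.}
In particular $\|B'\|_{L^2(\R^3)}\le C/L$. Since $B_*$ is bounded, Lemma \ref{lem:reg} applies with a constant $M$ independent of $L$. Thus $\sigma$ is uniformly Lipschitz in $\Omega_L$, and $B'$ is uniformly bounded in $C^{0,1/2}$ on each side of $\partial\Omega_L$. On these uniformly smooth domains,
$$
\|g\|_{L^\infty}\le C\|g\|_{L^2}^{1/4}\|g\|_{C^{0,1/2}}^{3/4}.
$$
Therefore
\begin{equation}\label{uniform}
\||u|-\rho\|_{L^\infty(\Omega_L)}+\|B-B_*\|_{L^\infty(\R^3)}\le CL^{-1/4}.
\end{equation}
Together with Proposition \ref{prop:approx} and $\Lambda\ge\frac34$, this gives all the estimates in the theorem.

\step{Step 3. Uniqueness.}
We now use the minimizer itself as a reference state. Put
$$
\hat\rho=|u|,\qquad \hat A_*=-\frac{j(u,A)}{|u|^2},\qquad \hat K=B .
$$
Since $u$ does not vanish, $(\hat\rho,\hat A_*)$ is gauge equivalent to $(u,A)$ in $\Omega_L$. By \eqref{GL}, we have $\partial_\nu\hat\rho=0$ and the three residuals vanish. In $\Omega_L^c$ the field $B$ is curl-free. This set has trivial first cohomology, so $B=\nabla\hat\chi$ there. As $B$ is continuous in $\R^3$, we have $\nabla_T\hat\chi=\hat K_T$ on $\partial\Omega_L$.

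By \eqref{uniform}, $|\nabla_T(\hat\chi-\chi)|\le CL^{-1/4}$ on $\partial\Omega_L$. The intrinsic and Euclidean distances on $\partial\Omega_L$ are comparable uniformly in $L$. So $\hat\chi-\chi$ extends to $\Omega_L$ with Lipschitz constant $CL^{-1/4}$, and this defines $\hat\chi$ in $\Omega_L$. Then $|\hat\rho-\rho|+|\hat\Xi-\Xi|\le CL^{-1/4}$, and the new reference state satisfies \eqref{hyp} for large $L$.

Let $(\tilde u,\tilde A)$ be another global minimizer, and split its energy around this state. We find
$$
0=GL_L(\tilde u,\tilde A)-GL_L(u,A)\ge\frac{1-\vt}2F_{\hat\rho}.
$$
Hence $\curl\tilde A=\curl A$ in $\R^3$, and after a gauge transformation $\tilde A=A$. The vanishing of $F_{\hat\rho}$ then says that $\tilde u/u$ is a constant of modulus one.
\end{proof}

\section{The first critical field}\label{sec:Hc1}
In this section $m>0$ is arbitrary, and a cruder splitting suffices. Let $B_M$ equal $h\nabla\psi(x/L)$ in $\Omega_L^c$ and $0$ in $\Omega_L$. The competitor $(1,0,B_M)$ has energy $G_M=\frac12\int_{\R^3}|B_M-h\ee|^2$. Let $\chi(x)=Lh\psi(x/L)$, where $\psi$ is extended to $\Omega$ by the function $\psi_1$ of Lemma \ref{lem:ext}. The field $B-B_M$ is divergence-free, hence orthogonal to $\nabla\chi-h\ee$. So every admissible pair satisfies
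\begin{equation}\label{crude}
GL_L(u,A)=G_M+F(u,A;\Omega_L)+\frac12\int_{\Omega_L^c}|B-B_M|^2-\int_{\Omega_L}\nabla\chi\cdot B .
\end{equation}
For a global minimizer, writing $F=F(u,A;\Omega_L)$, we deduce that
\begin{equation}\label{Fbound}
F\le\int_{\Omega_L}\nabla\chi\cdot B\le CL^{3/2}F^{1/2},\qquad\text{and hence}\qquad F\le CL^3 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:macro}]
{\bf Step 1. The case $h<H_*/R$.}
Given $\ve>0$, there are finitely many disjoint balls $U_i\subset\Omega$ and vectors $\xi_i$ with $|\xi_i|\le R$ such that
$$
\Big\|\nabla\psi_1-\sum_i\xi_i\mathbf 1_{U_i}\Big\|_{L^2(\Omega)}\le\ve .
$$
Slice $LU_i$ by planes orthogonal to $\xi_i$, and apply \eqref{disc} on almost every slice. This gives
$$
\int_{LU_i}\xi_i\cdot B\le\frac R{H_*}(1+\ve)F(u,A;LU_i)+C_\ve L^2 .
$$
Summing over $i$ and using \eqref{Fbound}, we obtain
$$
F\le\frac{hR}{H_*}(1+\ve)F+C\ve L^3+C_\ve L^2 .
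$$
Letting $L\to\infty$ and then $\ve\to0$ proves (1).

\step{Step 2. A configuration with a flux tube.}
Assume from now on that $h>H_*/R$. By \eqref{R}, there are points $x_0\ne x_1$ on $\partial\Omega$ and a smooth embedded curve from $x_0$ to $x_1$, of length $\ell$, with $h(\psi(x_1)-\psi(x_0))>H_*\ell$. We may assume that the curve lies in $\Omega$ apart from its endpoints, and that it meets $\partial\Omega$ orthogonally. Choose $n\ge1$ and a smooth $(v,\alpha)\in\mathcal C_n$, with energy $E=F(v,\alpha;\R^2)$, such that
\begin{equation}\label{gain}
2\pi n\,h\,(\psi(x_1)-\psi(x_0))-E\ell>0 .
\end{equation}
Let $D_r$ be a disc outside which $(v,\alpha)=(e^{in\theta},n\nabla\theta)$.

Prolong the curve slightly beyond its endpoints. Let $z=(z_1,z_2)$ be the coordinates in its normal planes with respect to a smooth positively oriented orthonormal frame. Let $\delta>0$ be small, and let $Z(x)=Lz(x/L)$. Denote by $Z^1,\dots,Z^N$ the points of $3r\mathbb Z^2\cap D_{\delta L/2}$. For large $L$ we have $c\delta^2L^2\le N\le C\delta^2L^2$, with constants independent of $\delta$. The planar configuration
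$$
v_L=\prod_{i=1}^Nv(\cdot-Z^i),\qquad \alpha_L=\sum_{i=1}^N\alpha(\cdot-Z^i)
$$
has energy $NE$, flux $2\pi nN$, and uniformly bounded field. Outside $D_{3\delta L/4}$ it satisfies $|v_L|=1$ and $\nabla_{\alpha_L}v_L=0$.

Pull $(v_L,\alpha_L)$ back by $Z$ to the tube $\{|Z|<\delta L\}\cap\overline{\Omega_L}$. Glue it to the pair $(1,0)$ on the rest of the sample, using $v_L\circ Z$ as transition function. We obtain a section and a connection of a Hermitian line bundle over $\overline{\Omega_L}$. This bundle is trivial, because $\overline\Omega$ is contractible. We have thus defined a smooth pair $(u,A)$ on $\overline{\Omega_L}$, whose field is
$$
B=(\curl\alpha_L)(Z)\,\nabla Z_1\times\nabla Z_2
$$
in the tube and zero elsewhere. In $\Omega_L^c$ we set $B=B_M+\nabla\phi$, where $\phi$ is the decaying harmonic function whose normal derivative is the inner trace $g=B\cdot\nu$.

\step{Step 3. Its energy.}
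In the tube, $\nabla Z_1$ and $\nabla Z_2$ are orthonormal up to $O(\delta)$. Each line $\{Z=\mathrm{const}\}$ crosses $\Omega_L$ along an arc of length $L(\ell+O(\delta))$, whose endpoints lie within $O(\delta L)$ of $Lx_0$ and $Lx_1$. By the coarea formula,
\begin{align*}
F(u,A;\Omega_L)&\le NLE\ell+C\delta^3L^3,\\
\int_{\Omega_L}\nabla\chi\cdot B&\ge NL\,2\pi n\,h\,(\psi(x_1)-\psi(x_0))-C\delta^3L^3 .
\end{align*}
The function $g$ is bounded and supported in a set of area $O(\delta^2L^2)$. The trace inequality $\|\phi\|_{L^4(\partial\Omega_L)}\le C\|\nabla\phi\|_{L^2(\Omega_L^c)}$ is scale invariant, and it gives
$$
\int_{\Omega_L^c}|\nabla\phi|^2\le C\|g\|_{L^{4/3}(\partial\Omega_L)}^2\le C\delta^3L^3 .
$$
By \eqref{crude} and \eqref{gain}, the energy of this competitor is at most $G_M-c\delta^2L^3+C\delta^3L^3$. Fixing $\delta$ small, we conclude that $\min GL_L\le G_M-c_0L^3$ for some $c_0>0$ and all large $L$.

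\step{Step 4. Consequences for minimizers.}
Now let $(u,A)$ be a global minimizer. By \eqref{crude} and Step 3,
$$
\int_{\Omega_L}\nabla\chi\cdot B\ge c_0L^3 .
$$
Since $|\nabla\chi|\le hR$, this proves the first claim in (2).

Let $\zeta=\min\{1,d/(\ve L)\}$. By \eqref{Fbound}, replacing $\nabla\chi$ by $\zeta\nabla\chi$ changes the last integral by at most $C\sqrt\ve L^3$. We fix $\ve$ so that this is less than $c_0L^3/2$. Suppose that $s=\inf|u|>0$. Then $B=-\curl(j/|u|^2)$ with $j=j(u,A)$, and an integration by parts yields
$$
\frac{c_0}2L^3\le\Big|\int_{\Omega_L}(\nabla\zeta\times\nabla\chi)\cdot\frac j{|u|^2}\Big|\le\frac{CL^{1/2}}s\|\nabla_Au\|_{L^2}\le\frac{CL^2}s .
$$
Hence $s\le C/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hc1}]
Theorem \ref{thm:below} gives $\liminf H_{c_1}(L)\ge H_c/R$. Since $H_*=H_c$ by Lemma \ref{lem:planar}, part (2) of Theorem \ref{thm:macro} gives $\limsup H_{c_1}(L)\le H_c/R$.
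\end{proof}

We close by comparing $R$ with the largest surface field, which is a lower bound for it by \eqref{surface}. Recall that the Newtonian potential $\Phi$ of an ellipsoid centered at the origin, defined by $-\Delta\Phi=\mathbf 1_\Omega$, is a quadratic polynomial in $\Omega$. If $\ee$ is a principal direction, then $\partial_\ee\Phi=-\mathcal N\,\ee\cdot x$ in $\Omega$, where $\mathcal N\in(0,1)$ is the demagnetizing factor.

\begin{proposition}\label{prop:examples}
If $\Omega$ is an ellipsoid and $\ee$ is a principal direction, then
$$
R=\max_{\partial\Omega}|\nabla\psi|=\frac1{1-\mathcal N}.
$$
For general $\Omega$, the ratio $R/\max_{\partial\Omega}|\nabla\psi|$ can be arbitrarily large.
\end{proposition}
\begin{proof}
{\bf Step 1. Ellipsoids.}
The normal derivative of $\partial_\ee\Phi$ jumps by $\ee\cdot\nu$ across $\partial\Omega$, so its exterior value is $(1-\mathcal N)\ee\cdot\nu$. Hence $\psi=\ee\cdot x-(1-\mathcal N)^{-1}\partial_\ee\Phi$ solves \eqref{psi}, and $\psi=\ee\cdot x/(1-\mathcal N)$ on $\partial\Omega$. Since $\dist_\Omega$ is the Euclidean distance, the supremum in \eqref{R} is attained on the chords parallel to $\ee$. The maximum of $|\nabla\psi|$ is attained where $\ee$ is tangent to $\partial\Omega$.

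\step{Step 2. Biconcave discs.}
Write $x=(x',x_3)$ and let $\ee$ be the vertical unit vector. Let $\zeta\ge0$ be smooth and supported in $\{|x'|<\frac12\}$, with $\zeta(0)=1$. For $s\in[0,1]$, put
$$
g_s(x')=|x'|^2(1-|x'|^2)_+^{1/2}+s\zeta(x').
$$
For $s>0$, the domain $\Omega^s=\{|x_3|<g_s(x')\}$ satisfies our assumptions, and its potential $\psi^s$ is odd in $x_3$. In the region $\{x_3>g_s\}$, the function $\psi^s$ solves a mixed problem, with a Neumann condition where $|x'|<1$ and a Dirichlet condition where $|x'|>1$. This problem makes sense for $s=0$ as well. The regions differ by smooth deformations supported away from the rim, so their solutions converge in $C^1$ up to the boundary as $s\to0$.

Thus $\max_{\partial\Omega^s}|\nabla\psi^s|$ stays bounded, and $\psi^s(0,s)\to\psi^0(0,0)$. This limit is positive by the maximum principle and Hopf's lemma. Testing \eqref{R} with the points $(0,\pm s)$ gives $R\ge\psi^s(0,s)/s\to\infty$.
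\end{proof}

For a ball, $\mathcal N=\frac13$ and $H_{c_1}(L)\to\frac23H_c$ whenever $\kappa\le1/\sqrt2$. The value $R=\frac32$ is also the large-radius limit of the isoflux ratio computed in \cite[Proposition 4.1]{Rom}.

\end{document}
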